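\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\U}{\mathsf U}
\newcommand{\V}{\mathsf V}
\newcommand{\W}{\mathsf W}
\newcommand{\Y}{\mathsf Y}
\newcommand{\Sh}{\mathsf S}
\newcommand{\E}{\mathsf E}

\begin{document}

\title[Quadratic twists in degree four]{The first moment of quadratic twists of degree four spinor $L$-functions}
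\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a cuspidal Siegel eigenform of degree two and level one which is not a Saito--Kurokawa lift, so that its spinor $L$-function belongs to a cusp form on $\GL(4)$. Suppose that $L(\frac12,\phi)\ne0$. We prove that the sum of $L(\frac12,\phi\otimes\chi_{-D})$ over the fundamental discriminants $-D$ with $0<D\le X$ is $X^{1+o(1)}$. The upper bound is the Lindel\"of hypothesis on average for this family. Both bounds use an essentially optimal large sieve inequality for forms of half-integral weight and varying level.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the central values of the quadratic twists of an automorphic form comes from their first moment. For $\GL(2)$ such moments were evaluated in \cite{BFH90,MM}, and Luo and Ramakrishnan \cite{LR} deduced that these values determine a newform. Degree three was reached by Soundararajan \cite{So} for the cube of a Dirichlet $L$-function, and by means of multiple Dirichlet series in \cite{BFH04,DGH,CD}. Hua and Huang \cite{HH} evaluated the twisted first moment for all Hecke--Maass cusp forms for $\SL(3,\Z)$. They point out that passing to $\GL(n)$ with $n>3$ appears to be difficult.

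In degree four, the sharp results in the literature concern $L$-functions which factor. Heath-Brown's quadratic large sieve \cite{HB} gives the bound $X^{1+\eps}$ for a product of two factors of degree two. Asymptotic formulas for squares are due to Li \cite{Li} and Shen--Stucky \cite{SS}, after conditional work of Soundararajan--Young \cite{SY}. For two distinct factors, see \cite{Mix}, where the lower bounds are conditional. For a cusp form on $\GL(4)$ the quadratic large sieve gives only $X^{3/2+\eps}$. Here we find the true exponent for the cusp forms on $\GL(4)$ that come from Siegel modular forms, provided that their own central value is not zero.

Write $T=(n,r,m)$ for the positive definite integral form $nx^2+rxy+my^2$, and put $D(T)=4nm-r^2$. Let
\[
 \phi(\tau,z,\tau')=\sum_T a(T)D(T)^{\frac k2-\frac34}e(n\tau+rz+m\tau')
\]
be a nonzero cuspidal Hecke eigenform of even weight $k$ for $\operatorname{Sp}(4,\Z)$, not a Saito--Kurokawa lift. Its spinor $L$-function is
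\[
 L(s,\phi)=\prod_pQ_p(p^{-s})^{-1},\qquad Q_p(t)=1-\lambda_pt+\lambda_p't^2-\lambda_pt^3+t^4 .
\]
The roots of $Q_p$ have modulus one by Weissauer \cite{We}. By Pitale--Saha--Schmidt \cite{PSS}, $L(s,\phi)$ is the $L$-function of a cuspidal representation of $\GL(4)$ of symplectic type. Hence it is entire, and the central values of its quadratic twists are nonnegative \cite{LaR}. The symbol $\sum^\flat$ will denote a sum over $D>0$ such that $-D$ is a fundamental discriminant.

\begin{theorem}\label{thm1}
Suppose that $L(\frac12,\phi)\neq0$. For every $\eps>0$ and all sufficiently large $X$,
\[
 X^{1-\eps}\ll_{\phi,\eps}\ \sumb_{D\le X}L(\tfrac12,\phi\otimes\chi_{-D})\ \ll_{\phi,\eps}X^{1+\eps}.
\]
\end{theorem}

\begin{remark}
The root number of $L(s,\phi)$ is $+1$, and forms with $L(\frac12,\phi)\ne0$ exist in every large even weight \cite{Bl}. For such a form and any $\delta>0$, the upper bound gives $L(\frac12,\phi\otimes\chi_{-D})\le X^\delta$ for all but $O(X^{1-\delta+\eps})$ of the $D\le X$. We do not know another way to obtain the lower bound, even under the Riemann hypothesis. Our proof of it uses Siegel's theorem and is ineffective.
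\end{remark}

\begin{remark}
We do not obtain an asymptotic formula, and so we do not obtain a determination theorem in degree four. We treat only level one.
\end{remark}

We deduce Theorem \ref{thm1} from a statement about Fourier coefficients, using the formula conjectured by B\"ocherer and proved by Furusawa and Morimoto \cite{FM}. Let $[T]$ run over $\SL(2,\Z)$-classes, let $w(T)$ be the order of the stabilizer of $T$, and put
\[
 B(D)=\sum_{[T]:\,D(T)=D}\frac{a(T)}{w(T)} .
\]
This sum has about $D^{1/2}$ terms, which are of size one on average. The next theorem shows that it has square-root cancellation in mean square, and no more.

\begin{theorem}\label{thm2}
For every $\eps>0$ we have
\[
 \mathcal M(X):=\sumb_{D\le X}|B(D)|^2\ll_{\phi,\eps}X^{\frac32+\eps}.
\]
If $L(\frac12,\phi)\ne0$, then also $\mathcal M(X)\gg_{\phi,\eps}X^{\frac32-\eps}$ for all sufficiently large $X$.
\end{theorem}

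The $m$-th Fourier--Jacobi coefficient of $\phi$ gives a form of weight $k-\frac12$ and level $4m$. This construction of Eichler and Zagier \cite{EZ} has been used with one fixed $m$ to study the $a(T)$, for example in \cite{JLS}. We use all $m\le X^{1/2+\eps}$ at once. Then $B(D)$ is the $D$-th coefficient of a sum of forms of different levels, and the Hecke relations show that these forms are almost orthogonal.

For the lower bound we correlate $B(D)$ with the coefficients of the same forms. The correlation is a Rankin--Selberg convolution of $\phi$ with a Saito--Kurokawa lift. It has a pole with residue proportional to $L(\frac12,\phi)$, by an identity which goes back to Kohnen--Skoruppa \cite{KS} and Gritsenko \cite{Gr}.

Both halves need a large sieve inequality. Let $S(N)$ be the space of cusp forms of weight $k-\frac12$ on $\Gamma_0(4N)$. For $f\in S(N)$ write
\[
 f(\tau)=\sum_{D\ge1}c_f(D)D^{\frac k2-\frac34}e(D\tau),\qquad \|f\|^2=\lim_{x\to\infty}\frac1x\sum_{D\le x}|c_f(D)|^2 .
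\]
Up to a factor depending only on $k$, this is the Petersson norm for the invariant probability measure. Let $S^\perp(N)$ be the orthogonal complement in $S(N)$ of the subspaces $S(N/p)$, $p\mid N$.

\begin{theorem}\label{thm3}
For $X,Q\ge1$ and any $f_N\in S^\perp(N)$ we have
\[
 \sum_{D\le X}\Big|\sum_{N\le Q}c_{f_N}(D)\Big|^2\ll_{k,\eps}(X+Q^2)^{1+\eps}\sum_{N\le Q}\|f_N\|^2 .
\]
\end{theorem}

We derive this from Young's large sieve for rational numbers \cite{Yo}. The constant $X+Q^2$ is just what is needed, since $Q$ will be about $X^{1/2}$.

Section \ref{sec:prelim} collects facts about Hecke operators, Jacobi forms and Eisenstein series. Theorem \ref{thm2} is proved in \S\ref{sec:thm2}, assuming Theorem \ref{thm3}, and Theorem \ref{thm1} follows in \S\ref{sec:thm1}. The proof of Theorem \ref{thm3}, which is independent of the rest, is in \S\ref{sec:thm3}.

\section{Notation and preliminary results}\label{sec:prelim}

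Implied constants may depend on $\phi$ and $\eps$, and the value of $\eps$ may change from line to line. Since the Hecke eigenvalues are real, we may assume that the $a(T)$ are real. Functions of $T$ are extended by zero to forms that are not integral. For $j\in\Z$ put $n_j=n+rj+mj^2$ and $r_j=r+2mj$.

\subsection{Hecke relations}
The restrictions $T_L$ of $T$ to the $p+1$ sublattices $L$ of index $p$ are $(p^2n,pr,m)$ and $(n_j,pr_j,p^2m)$ for $j\bmod p$. Let $\nu(T)$ be the number of zeros of $T$ on $\PP^1(\mathbb F_p)$. In our normalization, the formulas of Andrianov \cite{An} for the Hecke operators read
\begin{gather}
 a(pT)+p^{-\frac12}\sum_La(T_L/p)+a(T/p)=\lambda_pa(T),\label{H1}\\
 p^{-\frac12}\sum_L\big(a(T_L)+a(T_L/p^2)\big)+\Big(1+\frac{\nu(T)-1}p\Big)a(T)=\lambda_p'a(T).\label{H2}
\end{gather}
Add \eqref{H1} for $p^{i+1}T$ and $p^{i-1}T$, and subtract \eqref{H2} for $p^iT$. For $i\ge1$ this gives
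\begin{equation}\label{rec}
 a(p^{i+2}T)-\lambda_pa(p^{i+1}T)+\lambda_p'a(p^iT)-\lambda_pa(p^{i-1}T)+a(p^{i-2}T)=0 .
\end{equation}

\begin{lemma}\label{sugano}
Let $-D_0$ be fundamental. For $e,f\ge1$,
\[
 \sum_{\substack{[T]\ \mathrm{primitive}\\ D(T)=D_0f^2}}\frac{a(eT)}{w(T)}=B(D_0)f^{\frac12}\prod_pu_p(v_p(e),v_p(f)),
\]
where $u_p(i,j)\ll(1+i+j)^7$ with an absolute constant, and
\[
 Q_p(t)\sum_{i\ge0}u_p(i,0)t^i=(1-p^{-\frac12}t)(1-\chi_{-D_0}(p)p^{-\frac12}t).
\]
\end{lemma}

\begin{proof}
This is Sugano's formula \cite{Su} for the spherical Bessel function; see \cite[\S2]{KST} for its classical form. The bound holds because the Satake parameters have modulus one.
\end{proof}

\begin{lemma}\label{prim}
For large $X$ we have $\displaystyle\Sigma(X):=\sum_{[T]\ \mathrm{primitive},\ D(T)\le X}a(T)^2/w(T)\gg X^{\frac32-\eps}$.
\end{lemma}

\begin{proof}
By Rankin--Selberg theory \cite{Ka}, the sum over all classes is asymptotic to $cX^{3/2}$ with $c>0$. Fix a prime $p$, a fundamental discriminant $-D_0$, and $e,f$ prime to $p$. Let $\sigma(i,l)^2$ be the sum of $a(p^ieT)^2/w(T)$ over the primitive classes with $D(T)=D_0f^2p^{2l}$.

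If $l=0$, no $T_L/p^2$ is integral, and the integral $T_L/p$ arise from $T$ by composition with the at most two ideals of norm $p$. If $l\ge1$, exactly one $T_L/p$ is integral, and it is $pT'$ with $T'$ primitive. With the weights $1/w$, the map $T\mapsto T'$ has degree $p$ if $l\ge2$, and degree at most $p+1$ if $l=1$. So \eqref{H1} gives
\begin{gather*}
 \sigma(1,0)\ll\sigma(0,0),\qquad \sigma(1,1)\ll\sigma(0,1)+\sigma(1,0),\\
 \sigma(1,l)\le4\sigma(0,l)+\sigma(1,l-1)\quad(l\ge2).
\end{gather*}
Subtracting \eqref{H2} for $eT$ from \eqref{H1} for $peT$ gives $\sigma(2,l)\ll\sigma(1,l)+\sigma(0,l)+\sigma(0,l-1)$, where $\sigma(0,-1)=0$. Now \eqref{rec} shows that $\sigma(i,l)\ll(1+i)^3\sum_{l'\le l}\sigma(0,l')$.

Applying this at each prime dividing the content, we find that the forms of content $e$ contribute $O(X^\eps\Sigma(X/e^2))$. Therefore $X^{3/2}\ll X^\eps(E\,\Sigma(X)+X^{3/2}E^{-2})$ for every $E\ge1$. Take $E=X^\eps$.
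\end{proof}

\subsection{Jacobi forms}
We consider functions $b(T)$ with $b(n_j,r_j,m)=b(n,r,m)$ for all $j$. We call $b$ \emph{modular on} a congruence subgroup $\Gamma$ if, for every $m$,
\[
 \sum_{n,r}b(n,r,m)(4nm-r^2)^{\frac k2-\frac34}e(n\tau+rz)
\]
is a Jacobi cusp form of weight $k$ and index $m$ on $\Gamma\ltimes\Z^2$. If $\Gamma=\SL(2,\Z)$ we just say modular. Thus $a$ is modular. Put
\[
 \|b\|_m^2=\limsup_{x\to\infty}\frac1x\sum_{r\bmod 2m}\ \sum_{n:\,0<4nm-r^2\le x}|b(n,r,m)|^2 .
\]
On Jacobi cusp forms the limit exists, and the associated inner product $\langle\ ,\ \rangle_m$ is a constant multiple of $m^{1-k}$ times the normalized Petersson product. By \cite{KS},
\begin{equation}\label{KSbound}
 \sum_{m\le M}\|a\|_m^2\ll M .
\end{equation}

For each prime $p$ define the following operators. We omit the subscript $p$ when it is clear.
\begin{align*}
 \U b(T)&=p^{-\frac12}b(n,r/p,m/p^2), & \Y b(T)&=p^{-\frac12}\sum_{j\bmod p}b(n_j,pr_j,p^2m),\\
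 \V b(T)&=p^{-\frac12}b(pn,r,m/p)+b(T/p), & \W b(T)&=b(pT)+p^{-\frac12}\sum_{j\bmod p}b(n_j/p,r_j,pm),\\
 \Sh b(T)&=b(pT), & \eta b(T)&=p^{-1}\mathbf 1_{p\nmid m}\,b(T).
\end{align*}
Here $\sqrt p\,\U$ and $\sqrt p\,\V$ are normalizations of $U_p$ and $V_p$ of \cite[\S4]{EZ}. The operators $\Y$ and $\W$ come from the opposite double cosets of the Jacobi group. These four operators preserve modularity, and $\Y\W=\W\Y$. Operators at different primes commute.

The operator $\W$ is a sum over $p^3+p^2$ cosets, which the Jacobi group permutes transitively, and $\Sh$ is the sum over $p^3$ of them. So if $b$ is modular on $\Gamma_0(d)$ and $p\nmid d$, then $\Sh b$ is modular on $\Gamma_0(dp)$, and
\begin{equation}\label{avgS}
 \text{the average of $\Sh b$ over }\Gamma_0(dp)\backslash\Gamma_0(d)\text{ is }\tfrac p{p+1}\W b .
\end{equation}
For modular $b,b'$, a change of variables and \eqref{avgS} give
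\begin{equation}\label{adj}
\begin{split}
 \langle b,\U b'\rangle_{p^2m}&=p^{-2}\langle\Y b,b'\rangle_m,\\
 \langle b,\V b'\rangle_{pm}&=\langle(\W-\Sh+p^{-2}\Sh)b,b'\rangle_m=p^{-1}\langle\W b,b'\rangle_m .
\end{split}
\end{equation}
From the definitions one finds
\begin{gather}
 \Y\U=1,\qquad \W\U=\V,\qquad \Y\V=\W,\qquad \W\eta=\Y\eta=\eta\V=\eta\U=0,\label{rels}\\
 \W\V b(T)=\frac{b(p^2n,pr,m)+\sum_jb(n_j/p^2,r_j/p,m)}{\sqrt p}+\Big(1+\frac{\#\{j\bmod p:p\mid n_j\}}p\Big)b(T).\label{WV}
\end{gather}
Hence \eqref{H1} and \eqref{H2} become
\begin{equation}\label{hecke}
 (\V+\W)a=\lambda_pa,\qquad(\Y+\U+\W\V-\eta)a=\lambda_p'a .
\end{equation}

The next lemma is due to Kohnen and Skoruppa \cite{KS} when $N=1$. The factorization of $Q_p$ in the proof is Gritsenko's \cite{Gr}.

\begin{lemma}\label{KSlemma}
Let $N$ be square-free. Let $F$ be modular, supported on the index $m=N$, and such that $\W_pF=0$ for all $p$. Put $G=\sum_{l\ge1}F|V_l=\prod_p(1-\sqrt p\,\V_p+p\U_p)^{-1}F$. For large $\Re s$,
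\[
 \sum_m\langle a,G\rangle_mm^{-s}=\langle a,F\rangle_NN^{-s}L(s+\tfrac12,\phi)\prod_{p\nmid N}(1-p^{-2s-2}).
\]
\end{lemma}

\begin{proof}
Let $t=t_p=p^{-s-1/2}$. By \eqref{adj} the left side is $N^{-s}\langle\prod_p(1-\W t+\Y t^2)^{-1}a,F\rangle_N$. Multiplying out with \eqref{rels} and using \eqref{hecke}, we get
\[
 (1-\W t+\Y t^2)(1-\eta t^2)(1-\V t+\U t^2)a=Q_p(t)a .
\]
So we may replace $(1-\W t+\Y t^2)^{-1}$ by $Q_p(t)^{-1}(1-\eta t^2-\V t+\U t^2)$. By \eqref{adj}, $F$ is orthogonal to the images of $\V$ and $\U$, and the lemma follows.
\end{proof}

\subsection{Forms of half-integral weight}
Put
\[
 c_m(D;b)=\sum_{r\bmod2m}b\Big(\frac{D+r^2}{4m},r,m\Big),
\]
\[
 f_m[b]=\sum_Dc_m(D;b)D^{\frac k2-\frac34}e(D\tau),\qquad g_m[b]=\sum_nb(n,0,m)n^{\frac k2-\frac34}e(n\tau).
\]
Let $b$ be modular, with theta decomposition $\sum_rh_r\theta_{m,r}$ in index $m$. Then $f_m[b]=\sum_rh_r(4m\tau)$, and $g_m[b]$ is a multiple of $h_0$. The transformation laws of the $h_r$ \cite[\S5]{EZ} show that $f_m[b]\in S(m)$ and
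\begin{equation}\label{fricke}
 f_m[b]=c\cdot g_m[b]\,|\,\iota_m,\qquad (g|\iota_m)(\tau)=(-2i\sqrt m\,\tau)^{\frac12-k}g\Big(\frac{-1}{4m\tau}\Big).
\end{equation}
Here $c$ depends only on $k$, and $\iota_m$ is unitary.

Let $\mathcal P_m$ be the orthogonal projection onto $S(m)$, that is, the average over $\Gamma_0(4m)$. By the Chinese remainder theorem $\mathcal P_m\mathcal P_{m'}=\mathcal P_{(m,m')}$. Hence $S(m)$ is the orthogonal sum of the $S^\perp(N)$ with $N\mid m$.

\begin{lemma}\label{trace}
Let $p$ be odd, and let $b$ be modular with $\Y_pb=0$. Then
\[
 \mathcal P_mf_{pm}[b]=\theta p^{-\frac12}f_m[\W_pb],
\]
where $\theta=1$ if $p\mid m$ and $\theta=p/(p+1)$ otherwise.
\end{lemma}

\begin{proof}
We have $g_{pm}[b]|\iota_{pm}=g|\iota_m$ with $g(\tau)=p^{1/4-k/2}g_{pm}[b](\tau/p)$. By \eqref{fricke} we must project $g$ onto $S'=S(m)|\iota_m^{-1}$. The forms in $S'$ are fixed by integer translations and by $\Gamma(4m)$. So we may first average $g$ over such elements. The average over translations is $p^{-1/2}g_m[\Sh b]$.

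Let $p\mid m$. The sum over $j$ in $\W b(n,0,m)$ is empty unless $p\mid n$, and then it is a multiple of $\Y b(n/p,0,m/p)=0$. Thus $g_m[\Sh b]=g_m[\W b]$, which lies in $S'$.

Let $p\nmid m$. Take the coset representatives in \eqref{avgS} from $\Gamma(4m)$, whose action commutes with taking $h_0$. The corresponding average of $g_m[\Sh b]$ is $\frac p{p+1}g_m[\W b]$, which lies in $S'$.
\end{proof}

\subsection{Eisenstein series}\label{rankone}
Let $N$ be square-free and $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$. Let $\Psi$ be a rapidly decreasing measure on $\Gamma_0(N)\backslash\mathbb H$, lifted to $\mathbb H$, and put
\[
 I(\Psi,z)=\int_{\Gamma_\infty\backslash\mathbb H}(\Im\tau)^{\frac{1+z}2}\,d\Psi(\tau),\qquad
 \Xi_1(z)=(z^2-1)\xi(1+z)\prod_{p\mid N}(1-p^{-1-z}).
\]
For $p\mid N$ let $e_p$ be the average over $\Gamma_0(N)\backslash\Gamma_0(N/p)$. Then $\Xi_1(z)I(\Psi,z)$ is entire and bounded in vertical strips, and $I(\Psi,z)=I(M(z)\Psi,-z)$, where
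\begin{equation}\label{Mz}
 M(z)=\frac{\xi(z)}{\xi(1+z)}\prod_{p\mid N}\big(e_p+\gamma_p(z)(1-e_p)\big),\qquad\gamma_p(z)=\frac{p^{-z}-p^{-1}}{1-p^{-1-z}} .
\end{equation}
To see this, we may suppose that $\Psi$ has level $d\mid N$ and $e_p\Psi=0$ for all $p\mid d$. With $s=(1+z)/2$, the integral of the Eisenstein series $E(d\tau,s)$ against $\Psi$ over $\Gamma_0(d)\backslash\mathbb H$ is then $I(\Psi,z)\prod_{p\mid d}(p^s-p^{-s})$. Both claims follow from the properties of $\xi(2s)E(\tau,s)$.

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

\subsection{The upper bound}
Put $a^\circ=\prod_p(1-\U_p\Y_p)a$. This function is modular, and $\Y_pa^\circ=0$ for all $p$. It agrees with $a$ on fundamental discriminants, since the image of $\U_p$ vanishes there. Write $f_m=f_m[a^\circ]$.

\begin{lemma}\label{old}
With $e$ running over odd square-free integers, we have
\[
 \sum_{em\le M}e\,\|\mathcal P_mf_{em}\|^2\ll M^{1+\eps}.
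\]
\end{lemma}

\begin{proof}
Let $\Pi_p$ be the operator that replaces $b(n,r,m)$ by $0$ when $p^2\mid m$ and $p\mid r$, and let $\Pi=\prod_p\Pi_p$. If $p^2\mid m$, the terms with $p\mid r$ in $c_m(D;b)$ add up to a sum of values of $\sqrt p\,\Y_pb$. So $f_m[b]=f_m[\Pi b]$ if $\Y_pb=0$ for all $p$. The sum $c_m(D;\Pi b)$ has at most $2^{\omega(m)}$ nonzero terms. Applying Lemma \ref{trace} at each prime dividing $e$, we get
\begin{equation}\label{old1}
 e\,\|\mathcal P_mf_{em}\|^2\le2^{\omega(m)}\|\Pi\W_ea^\circ\|_m^2,\qquad \W_e=\prod_{p\mid e}\W_p .
\end{equation}
Now $\Pi_p\U_p=0$ and $\W(1-\U\Y)=\W-\V\Y$. So by \eqref{hecke},
\[
 \Pi\W_ea^\circ=\prod_{p\nmid e}\Pi_p\prod_{p\mid e}\mathsf R_p\,a,\qquad
 \mathsf R_p=\lambda_p\Pi_p-\Pi_p\V\,(1+\lambda_p'+\eta-\U-\W\V).
\]
For any $b$, modular or not, the definitions give
\[
 \|\U b\|_{p^2m}\le\|b\|_m,\quad\|\V b\|_{pm}\le2\|b\|_m,\quad\|\W b\|_m\le2p\|b\|_{pm},\quad
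 \|\Pi_p\V b\|_{pm}\le\frac3{\sqrt p}\|b\|_m .
\]
The last bound holds because a root of $r^2\equiv-D\pmod{4m}$ has at most two lifts to index $pm$ that survive $\Pi_p$.

Consider the seminorm $\|b\|_*^2=\sum_m\|b\|_m^2m^{-1-\eps}$. For it, $\Pi_p\V$ has norm at most $3/p$ and $\W\V$ has norm at most $4p$. As $|\lambda_p|\le4$ and $|\lambda_p'|\le6$, the $\mathsf R_p$ are bounded uniformly in $p$. Also $\|a\|_*<\infty$ by \eqref{KSbound}. Hence the sum of \eqref{old1} over $m\le M/e$ is $O(M^{1+\eps}/e)$, and we sum over $e$.
\end{proof}

\begin{lemma}\label{meansq}
If $|\alpha_m|\le1$, then
\[
 \sumb_{D\le X}\Big|\sum_{m\le M}\alpha_mc_m(D;a)\Big|^2\ll(X+M^2)^{1+\eps}M .
\]
\end{lemma}

\begin{proof}
Write $f_m=\sum_{N\mid m}f_{m,N}$ with $f_{m,N}\in S^\perp(N)$. The inner sum is the $D$-th coefficient of $\sum_Nh_N$, where $h_N=\sum_{l\le M/N}\alpha_{lN}f_{lN,N}$. Let $e(l)$ be the product of the odd primes dividing $l$. Rankin's trick gives $\sum_{l\le M}1/e(l)\ll M^\eps$. By Cauchy's inequality,
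\[
 \sum_N\|h_N\|^2\ll M^\eps\sum_{m\le M}\sum_{N\mid m}e(m/N)\|f_{m,N}\|^2 .
\]
The $f_{m,N}$ with $e(m/N)=e$ are orthogonal components of $\mathcal P_{m/e}f_m$. So the right side is $O(M^{1+\eps})$ by Lemma \ref{old}. Now apply Theorem \ref{thm3}.
\end{proof}

Let $D(T)=D$. The function $\vartheta(t)=\sum_{v\in\Z^2}\exp(-2\pi tT(v)/\sqrt D)$ satisfies $\vartheta(t)=t^{-1}\vartheta(1/t)$, so $\vartheta(1)+2\vartheta'(1)=0$. This says that
\[
 \sum_{v\ne0}\psi\Big(\frac{T(v)}{\sqrt D}\Big)=1,\qquad
 \psi(y)=(4\pi y-1)e^{-2\pi y}=\frac1{2\pi i}\int_{(\eps)}(2s-1)\Gamma(s)(2\pi y)^{-s}\,ds .
\]
Multiply by $a(T)/w(T)$ and sum over classes. Pairs consisting of a class and a primitive vector correspond to forms $(n,r,m)$ with $r$ taken modulo $2m$. Thus
\[
 B(D)=\sum_{j,m\ge1}c_m(D;a)\,\psi(j^2m/\sqrt D).
\]
For $D\le X$ the terms with $j^2m>X^{1/2+\eps}$ are negligible. In the other terms we insert the integral for $\psi$ and use Lemma \ref{meansq} for each $j$ and $s$. This gives
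\[
 \mathcal M(X)^{\frac12}\ll X^\eps\sum_{j\le X}\big(X\cdot X^{\frac12}j^{-2}\big)^{\frac12}\ll X^{\frac34+\eps},
\]
which is the upper bound.

\subsection{The test forms}
Let $N$ be odd and square-free. The modular functions in index $N$ that depend only on $D(T)$ are those fixed by the Atkin--Lehner involutions \cite[Theorem 5.2]{EZ}. Let $a_N^+$ be the orthogonal projection onto this space of the index $N$ part of $a$. Let $F_N$ be the projection of $a_N^+$ onto the subspace on which all $\W_p$ vanish. We show that the $F_N$ are not small.

\begin{lemma}\label{dihedral}
Let $\delta>0$, and let $-D$ be any negative discriminant with $D\le M^{1-\delta}$. For large $M$,
\[
 \sum_{\substack{m\le M\\(m,2D)=1}}\mu^2(m)c_m(D;a)^2\gg_\delta\frac{M^{1-\eps}}{\sqrt D}\sum_{\substack{[T]\ \mathrm{primitive}\\ D(T)=D}}a(T)^2 .
\]
\end{lemma}

\begin{proof}
The primitive classes form a group of order $h\ll D^{1/2+\eps}$. On it write $a=\sum_\chi\hat a(\chi)\chi$. Since $k$ is even, $\hat a(\bar\chi)=\hat a(\chi)$ is real. For our $m$ we have $c_m(D;a)=\sum_\chi\hat a(\chi)\lambda_\chi(m)$, where $\lambda_\chi(m)=\sum_{N\mathfrak a=m}\chi(\mathfrak a)$. Comparing Euler factors,
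\[
 \sum_{(m,2D)=1}\frac{\mu^2(m)\lambda_\chi(m)\lambda_{\chi'}(m)}{m^s}=L(s,\chi\chi')L(s,\chi\bar\chi')H_{\chi,\chi'}(s).
\]
The $L$-functions are primitive, $H_{\chi,\chi'}(s)\ll D^\eps$ for $\Re s\ge\frac12+\eps$, and $H_{\chi,\chi}(1)\gg D^{-\eps}$. Insert a smooth nonnegative weight in $m/M$ supported in $[\frac12,1]$, and shift the contour to $\Re s=\frac12+\eps$.

On this line the Epstein zeta function satisfies $\zeta_T(s)\ll|s|^{O(1)}(\min T)^{-1/2}$. Moreover $\sum_{[T]}1/\min T\ll D^\eps$, because $r^2\equiv-D\pmod{4m}$ has $O(m^\eps(m,D)^{1/2})$ solutions. For a primitive ring class character we have $L(s,\chi)=\sum_{[T]}\chi(T)\zeta_T(s)/w(T)$. Parseval's identity, applied to each order containing ours, therefore gives
\[
 \sum_\chi|L(s,\chi)|^2\ll|s|^{O(1)}D^{\frac12+\eps}.
\]
By Cauchy's inequality and Schur's test, the shifted integrals contribute in total $O(M^{1/2+\eps}D^{1/2}\sum_\chi\hat a(\chi)^2)$.

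A pole occurs only for $\chi'\in\{\chi,\bar\chi\}$, and these pairs have nonnegative summands. If $\chi^2\ne1$, the residue is $\gg M^{1-\eps}L(1,\chi_{-D})L(1,\chi^2)\gg M^{1-\eps}$, by Siegel's theorem and the standard zero-free region. If $\chi^2=1$, then $\lambda_\chi(m)^2\ge\lambda_1(m)$, and the same contour shift shows that the sum of $\lambda_1(m)$ is $\gg M^{1-\eps}$. So the total is $\gg M^{1-\eps}\sum\hat a(\chi)^2=M^{1-\eps}h^{-1}\sum a(T)^2$.
\end{proof}

\begin{lemma}\label{mass}
For large $M$ we have $\sum_{N\le M}\mu^2(2N)\|F_N\|_N^2\gg M^{1-\eps}$.
\end{lemma}

\begin{proof}
Let $f\in S(m)$ with $m\le M$. Then $\sum_{D\le M}|c_f(D)|^2\ll M^{1+\eps}\|f\|^2$, because the region $0\le\Re\tau<1$, $\Im\tau\ge1/M$ meets each $\Gamma_0(4m)$-orbit $O(M/m)$ times. For odd square-free $m$ we also have $\|f_m[a]\|^2\le2^{\omega(m)}\|a_m^+\|_m^2$. Sum Lemma \ref{dihedral} over $D\le M^{1-\delta}$ and use Lemma \ref{prim}. Since $\delta$ is arbitrary, we obtain
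\begin{equation}\label{mass1}
 \sum_{m\le M}\mu^2(2m)\|a_m^+\|_m^2\gg M^{1-\eps}.
\end{equation}

In an index prime to $p$, \eqref{WV} says that $\W\V=1+p^{-1}+p^{1-k}T_p$, where $T_p$ is the Hecke operator of \cite[\S4]{EZ}. By Skoruppa--Zagier \cite{SZ} its eigenvalues are those of elliptic cusp forms of weight $2k-2$. So Deligne's bound gives $\W\V\ge(1-p^{-1/2})^2\ge\frac16$ for odd $p$.

Let $m$ be odd and square-free, and $p\mid m$. The orthogonal projection onto the image of $\V_p$ in index $m$ is $\varpi_p=\V(\W\V)^{-1}\W$. By \eqref{adj}, $\|\varpi_pb\|_m^2\le6p^{-1}\|\W b\|_{m/p}^2$. The $\varpi_p$ commute with each other and with the Atkin--Lehner involutions, and $\W_pa_m^+=\lambda_pa_{m/p}^+$ by \eqref{hecke}. Expanding $1=\prod_{p\mid m}(\varpi_p+(1-\varpi_p))$, we find
\[
 \|a_m^+\|_m^2\le\sum_{eN=m}\frac{96^{\omega(e)}}e\|F_N\|_N^2 .
\]
With \eqref{mass1} this proves the lemma.
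\end{proof}

\subsection{A Rankin--Selberg convolution}
Fix an odd square-free $N$, and put $c_N(D)=c_N(D;F_N)$. By Lemma \ref{trace}, these are the coefficients of a form in $S^\perp(N)$. Its squared norm is at most $2^{\omega(N)}\|F_N\|_N^2$. Define
\begin{align*}
 \mathcal R_N(u)&=\sum_{(e,N)=1}e^{\frac12-2u}\sum_{[T]}\frac{a(eT)\,c_N(D(T))}{w(T)D(T)^u},\\
 \mathcal E_N(u)&=N^{2u}\prod_{p\mid N}(1+p^{1-2u})(1-p^{-2u}),\\
 \mathcal G(u)&=u(u-\tfrac12)^2(u-1)^2(u-\tfrac32)\,\xi(2u)\xi(2u-1)\xi(4u-2)\\
 &\qquad\times(2\pi)^{-2u}\Gamma(u+k-2)\Gamma(u+k-\tfrac32).
\end{align*}

\begin{lemma}\label{RS}
The function $\Theta_N=\mathcal G\,\mathcal E_N\mathcal R_N$ is entire and bounded in vertical strips. It satisfies $\Theta_N(u)=\Theta_N(\frac32-u)$ and
\[
 \Theta_N(1)=c\,2^{\omega(N)}N^2L(\tfrac12,\phi)\|F_N\|_N^2,
\]
where $c\ne0$ depends only on $k$.
\end{lemma}

\begin{proof}
\emph{Step 1: the lifts of $F_N$.} Write $F_N(T)=C(D(T))$, with $C(D)=0$ if there is no such form of index $N$. Put $\rho_d(D)=\prod_{p\mid d}(1+(\frac{-D}p))$, so that $c_N=\rho_NC$. For $p\mid N$, the equation $\W_pF_N=0$ says that
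\[
 C(p^2D)=-p^{-\frac12}\rho_p(D)C(D)
\]
for all discriminants $-D$. For $d\mid N$ define
\[
 G_d(T)=\sum_e\sqrt e\,(\rho_dC)(D(T)/e^2),
\]
where $(e,d)=1$, $T/e$ is integral, and $N/d$ divides $m/e$. Then $G_1=\sum_lF_N|V_l$, and $\mathcal R_N(u)=\sum_{[T]}a(T)G_N(T)w(T)^{-1}D(T)^{-u}$. For $p\mid N/d$, separating the terms with $p\mid e$ gives
\begin{equation}\label{Gp}
 G_d(pT)=\sqrt p\,G_d(T)-p^{-\frac12}G_{dp}(T),\qquad G_{dp}(pT)=-p^{-\frac12}G_{dp}(T).
\end{equation}
The first identity shows by induction that $G_d$ is modular on $\Gamma_0(d)$.

There is a second action of $\SL(2,\Z)$, by change of variables in $T$. It is the usual action on the point $z_T=(r+i\sqrt{D(T)})/2m$, and for it $G_d$ is invariant under $\Gamma_0(N/d)$. Let $\E_p$ be the average $e_p$ for this action, and $\E_p'$ the average $e_p$ for the action on Jacobi forms. We claim that for $p\mid N/d$,
\begin{equation}\label{EE}
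 \E_pG_d=\frac{G_{dp}}{p+1},\qquad\E_pG_{dp}=G_{dp},\qquad\E_p'G_d=G_d,\qquad\E_p'G_{dp}=\frac{2p}{p+1}G_d .
\end{equation}

The two middle identities are clear. At $p$, the conditions on $e$ in $G_d(T)$ say that $T/e$ is integral and vanishes at $(0:1)$ modulo $p$. In $G_d(n_j/p,r_j,pm)$ they say the same with $(1:j)$ in place of $(0:1)$. Hence
\[
 (p+1)\E_pG_d(T)=G_d(T)+\sum_{j\bmod p}G_d(n_j/p,r_j,pm).
\]
If $p\nmid T$, this equals $G_{dp}(T)$, since $\nu(T)=\rho_p(D(T))$. By \eqref{Gp} the equality passes from $T$ to $pT$, so it always holds. This proves the first identity. Together with \eqref{Gp} it also gives $\sqrt p\,\W_pG_d=(p-1)G_d$. Applying \eqref{avgS} to $G_{dp}=pG_d-\sqrt p\,\Sh G_d$, we get the last identity.

\emph{Step 2: a double Dirichlet series.} For $G$ in the span of the $G_d$, and with $x=2s-1$, $y=2w-1$, put
\[
 Z(G;x,y)=\frac{\Gamma(w+k-\frac32)\Gamma(s+w+k-2)}{2^s(2\pi)^{s+2w}}\sum_{m}\sum_{r\bmod2m}\sum_n\frac{a(T)G(T)}{m^sD(T)^w}.
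\]
The series converges absolutely when $\Re x$ and $\Re y$ are large.

Since $m^{-s}=(2\Im z_T/\sqrt{D(T)})^s$, the terms with a fixed $D(T)$ form an integral $I(\Psi,x)$ as in \S\ref{rankone}, with $\Psi$ discrete. The terms with a fixed $m$, multiplied by $\Gamma(w+k-\frac32)(m/\pi)^w$, form an integral $I(\Psi,y)$. There the density of $\Psi$ is a multiple of $(\Im\tau)^{k-1/2}\sum_rh_r\overline{h_r'}$, where $h_r$ and $h_r'$ are the theta components of $a$ and $G$. Let $M$ and $M'$ be the operators \eqref{Mz} formed with $\E_p$ and $\E_p'$. We obtain
\begin{equation}\label{FE}
 Z(G;x,y)=Z(M(x)G;-x,x+y),\qquad Z(G;x,y)=Z(M'(y)G;x+2y,-y).
\end{equation}

We continue $Z$ by the convexity argument of \cite{BFH04,DGH}. Put
\[
 \Xi(x,y)=\Xi_1(x)\Xi_1(y)\Xi_1(x+y)\Xi_1(x+2y).
\]
Apply \S\ref{rankone} and the Phragm\'en--Lindel\"of principle to each of the above integrals. For a large constant $A$, it follows that $\Xi Z$ is holomorphic and bounded in vertical strips on the tubes with bases
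\[
 \{y>A,\ x+y>A\}\quad\text{and}\quad\{x>A,\ x+2y>A\}.
\]
The two equations \eqref{FE} hold on these tubes respectively. They extend $\Xi Z$, with the same properties, to the tubes with bases $\{x<-A,\ x+2y>A\}$ and $\{y<-A,\ x+y>A\}$. The four bases form a chain in which only neighbours meet, and their convex hull is $\mathbb R^2$. By Bochner's tube theorem, $\Xi Z$ is entire and bounded in vertical strips, and \eqref{FE} holds everywhere.

The residue of $Z(G;x,y)$ at $x=1$ depends only on $\prod_p\E_pG$. For $G=G_N$ it is a nonzero absolute constant times
\begin{equation}\label{resx}
 (2\pi)^{-2u}\Gamma(u+k-2)\Gamma(u+k-\tfrac32)\mathcal R_N(u),\qquad u=1+y/2 .
\end{equation}
Restricting $\Xi Z$ to $x=1$, we see that $\Theta_N(u)$ is holomorphic and bounded in vertical strips for $\Re u>\frac12$.

\emph{Step 3: the functional equation.} Three applications of \eqref{FE} give
\[
 Z(G_N;x,y)=Z\big(M'(x+y)M(x+2y)M'(y)G_N;\,x,-x-y\big).
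\]
Take residues at $x=1$. The factors $\xi$ contribute $\xi(2u-2)\xi(4u-3)/(\xi(2u)\xi(4u-2))$. By \eqref{EE}, $\E_p\E_p'G_N=\kappa G_N$ with $\kappa=2p/(p+1)^2$. Put $\alpha=\gamma_p(y)$, $\beta=\gamma_p(1+2y)$ and $\gamma=\gamma_p(1+y)$. The factor at $p\mid N$ is then
\[
 \big(\kappa+(1-\kappa)\alpha\big)\big(\kappa+(1-\kappa)\gamma\big)+\beta\kappa(1-\kappa)(1-\alpha)(1-\gamma).
\]
With $q=1/p$ and $t=p^{-y}$, this equals
\[
 \frac{q(1+t)\big[(1-q)^2(q+t)(1+qt)-2q(1+q^2)(1-t)^2\big]}{(1+q)^2(1-q^2t^2)(1-q^2t)}
 =\frac{q(1+t)(t-q)}{(1+qt)(1-q^2t)},
\]
which is $\mathcal E_p(\frac32-u)/\mathcal E_p(u)$. Hence $\Theta_N(u)=\Theta_N(\frac32-u)$. In particular $\Theta_N$ is entire and bounded in vertical strips.

\emph{Step 4: the value at $u=1$.} Since $\Xi Z$ is entire and $\Xi_1(y)$ has a pole at $y=0$, near $(1,0)$ we have
\[
 Z(G_N;x,y)=\frac{y\,H(x,y)}{(x-1)(x+y-1)(x+2y-1)}
\]
with $H$ holomorphic. The residue along $x=1$ is $H(1,y)/2y$. So by \eqref{resx}, the residue of $\mathcal R_N$ at $u=1$ is a fixed nonzero multiple of $H(1,0)$.

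The residue along $x+y=1$ is $H(x,1-x)/(x-1)$. We can also compute it from
\[
 Z(G_N;x,y)=\frac{\xi(x)}{\xi(1+x)}Z(G_N;-x,x+y).
\]
With $s'=(1-x)/2$, at first for large $\Re s'$, it equals
\[
 \frac{2\xi(x)}{\xi(1+x)}\cdot\frac{\Gamma(k-\frac12)\Gamma(s'+k-1)}{2^{s'}(2\pi)^{s'+2}}\sum_m\langle a,G_N\rangle_mm^{-s'} .
\]
By \eqref{EE}, $\langle a,G_N\rangle_m=\langle a,G_1\rangle_m\prod_{p\mid N}\frac{2p}{p+1}$. Insert Lemma \ref{KSlemma} and continue analytically to $x=1$. This shows that $H(1,0)$ is a fixed nonzero multiple of
\[
 L(\tfrac12,\phi)\|F_N\|_N^2\prod_{p\mid N}\frac{2p}{(p+1)(1-p^{-2})}.
\]
As $\mathcal G$ has a simple zero at $u=1$, the formula for $\Theta_N(1)$ follows.
\end{proof}

\subsection{The lower bound}
Assume that $L(\frac12,\phi)\ne0$, and let $X$ be large. By Lemma \ref{mass} and \eqref{KSbound}, there is an $M$ with $X^{1/2-2\eps}\le M\le X^{1/2-\eps}$ such that
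\[
 \mathcal N:=\sum_N\|F_N\|_N^2\gg X^{\frac12-2\eps}.
\]
Here and below, $N$ runs over the odd square-free integers in $(M/2,M]$.

The functional equation in Lemma \ref{RS} gives
\[
 \Theta_N(1)=\frac1{2\pi i}\int_{(A)}g(u)\mathcal E_N(u)\mathcal R_N(u)\,du
\]
for large $A$, where
\[
 g(u)=\mathcal G(u)(4u-3)^2e^{(u-1)(u-\frac12)}\Big(\frac1{u-1}+\frac1{u-\frac12}\Big).
\]
The function $g$ is independent of $N$. It is holomorphic for $\Re u>\frac12$ and decays rapidly in vertical strips there. Summing over $N$, we get
\begin{equation}\label{low1}
 \mathcal N\ll\Big|\int_{(A)}g(u)\sum_NN^{-2}\mathcal E_N(u)\mathcal R_N(u)\,du\Big| .
\end{equation}

We now remove a spinor $L$-function from the sum over $e$ in $\mathcal R_N$. Write $D=D_0f^2$ with $-D_0$ fundamental. Sorting forms by their content, Lemma \ref{sugano} gives
\[
 \sum_{[T]:\,D(T)=D}\frac{a(eT)}{w(T)}=B(D_0)f^{\frac12}\prod_p\tilde u_p(v_p(e),v_p(f)),
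\]
where $\tilde u_p(i,j)=\sum_{l\le j}p^{-l/2}u_p(i+l,j-l)$. Define $u_p'$ by $\sum_iu_p'(i,j)t^i=Q_p(t)\sum_i\tilde u_p(i,j)t^i$, and put $B_e(D)=B(D_0)f^{1/2}\prod_pu_p'(v_p(e),v_p(f))$. Then
\begin{equation}\label{low2}
 \mathcal R_N(u)=L^{(N)}(2u-\tfrac12,\phi)\sum_{(e,N)=1}e^{\frac12-2u}\sum_D\frac{B_e(D)c_N(D)}{D^u},
\end{equation}
where $L^{(N)}$ omits the Euler factors at $p\mid N$. By Lemma \ref{sugano},
\[
 B_e(D)\ll(ef)^\eps|B(D_0)|(f/e_2)^{\frac12},
\]
with $e_2$ the largest divisor of $e$ prime to $f$. Put
\[
 \Delta=\max_{1\le x\le X}x^{-\frac54}\mathcal M(x).
\]
For $K\le X$ we then have
\begin{equation}\label{low3}
 \sum_{D\le K}B_e(D)^2\ll(eX)^\eps\Delta K^{\frac54}\sum_{e_1e_2=e}\frac1{e_2}\sum_{\rad(e_1)\mid f}f^{-\frac32}\ll\frac{(eX)^\eps\Delta K^{\frac54}}{\rad(e)} .
\end{equation}

Insert \eqref{low2} into \eqref{low1}. The terms with $D>X$ are negligible for large $A$, because $N^2\le X^{1-2\eps}$. For the other terms we move the contour to $\Re u=\frac58$, which is allowed since $L(s,\phi)$ is entire. On this line
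\[
 N^{-2}\mathcal E_N(u)L^{(N)}(2u-\tfrac12,\phi)\ll M^{-\frac34+\eps}|u|^{O(1)}.
\]
Fix $u$ and $e$, and split the sum over $D$ into dyadic ranges. In each range apply Cauchy's inequality, then \eqref{low3} to one factor and Theorem \ref{thm3} to the sum over $N$. The series $\sum_ee^{-3/4+\eps}\rad(e)^{-1/2}$ converges, so we obtain
\[
 \mathcal N\ll X^\eps M^{-\frac34}\Delta^{\frac12}(X\mathcal N)^{\frac12}.
\]
Thus $\Delta\gg X^{-1-\eps}M^{3/2}\mathcal N\gg X^{1/4-\eps}$. That is, there is an $x\le X$ with $\mathcal M(x)\gg x^{5/4}X^{1/4-\eps}$. The upper bound $\mathcal M(x)\ll x^{3/2+\eps}$ forces $x\gg X^{1-\eps}$. Therefore $\mathcal M(X)\ge\mathcal M(x)\gg X^{3/2-\eps}$, and Theorem \ref{thm2} is proved. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

Furusawa and Morimoto \cite[Theorem 2]{FM} proved that, for every fundamental discriminant $-D<0$,
\[
 \frac{D^{k-\frac32}|B(D)|^2}{\langle\phi,\phi\rangle}=2^{2k-4}D^{k-1}\,
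 \frac{\Lambda(\frac12,\phi)\Lambda(\frac12,\phi\otimes\chi_{-D})}{\Lambda(1,\phi,\operatorname{Ad})}.
\]
Here $\Lambda$ denotes the product of the local factors over all places. The archimedean factors do not depend on $D$. Hence
\[
 |B(D)|^2=c_\phi\sqrt D\,L(\tfrac12,\phi)L(\tfrac12,\phi\otimes\chi_{-D})
\]
with $c_\phi>0$. If $L(\frac12,\phi)\neq0$, the sum in Theorem \ref{thm1} is therefore a positive multiple of $\sum^\flat_{D\le X}|B(D)|^2D^{-1/2}$. By Theorem \ref{thm2} and partial summation this is $O(X^{1+\eps})$. It is also at least $X^{-1/2}\mathcal M(X)\gg X^{1-\eps}$. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec:thm3}

Young's inequality \cite[Theorem 1.3]{Yo}, in its dual form, states that
\begin{equation}\label{young}
 \sum_{\substack{0<|cd|\le X\\(c,d)=1}}\Big|\sum_{q\le Q}\ \sums_{\chi\bmod q}\beta_\chi\chi(c)\bar\chi(d)\Big|^2\ll(X+Q^2)^{1+\eps}\sum_\chi|\beta_\chi|^2,
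\end{equation}
where $\chi$ runs over primitive characters. We first extend it to the projective line. Call a function on $\PP^1(\Z/q)$ \emph{new} if, for every $p\mid q$, its sum over each fibre of the map to $\PP^1(\Z/(q/p))$ is zero. Let $\|u\|^2$ be the mean value of $|u|^2$.

\begin{lemma}\label{proj}
If $u_q$ is a new function on $\PP^1(\Z/q)$ for each $q\le Q$, then
\[
 \sum_{\substack{|cd|\le X\\(c,d)=1}}\Big|\sum_{q\le Q}u_q(c:d)\Big|^2\ll(X+Q^2)^{1+\eps}\sum_q\|u_q\|^2 .
\]
\end{lemma}

\begin{proof}
The four terms with $cd=0$ are acceptable, since $|u_q|\ll q^{1/2+\eps}\|u_q\|$.

On $\PP^1(\Z/p^l)$ consider the functions
\[
 p^{i/2}\,\mathbf 1_{p^i\mid c}\,\chi(c/p^i)\bar\chi(d),\qquad0\le i\le l,\quad\chi\bmod p^{l-i},
\]
together with those obtained by exchanging $c$ and $d$ when $i\ge1$. They form an orthogonal basis, with squared norms between $\frac13$ and $1$. If $\chi$ is imprimitive and $l-i\ge2$, the function comes from $\PP^1(\Z/p^{l-1})$, so it does not occur in a new function $u$. The only other imprimitive character is the principal one with $l-i=1$. If also $i=0$, its coefficient in $u$ is
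\[
 -\frac{u(0:1)+u(1:0)}{p-1}\ll p^{-\frac12}\|u\|.
\]

Taking products over the primes dividing $q$, we get
\[
 u_q(c:d)=\sum_{\substack{q=g_1g_2\ell q_0\\ g_1\mid c,\ g_2\mid d\\(cd/g_1g_2,\,\ell)=1}}\sqrt{g_1g_2}\ \sums_{\chi\bmod q_0}\alpha(g_1,g_2,\ell,\chi)\,\chi(c/g_1)\bar\chi(d/g_2),
\]
where $\ell$ is square-free. With $\ell'=\ell/(\ell,g_1g_2)$, the coefficients belonging to a given $q$ satisfy $\sum\ell'|\alpha|^2\ll q^\eps\|u_q\|^2$.

For each pair $(c,d)$, the sum of $1/\ell'$ over $g_1\mid c$, $g_2\mid d$ and $\ell\le Q$ is $O((XQ)^\eps)$. Apply Cauchy's inequality in $(g_1,g_2,\ell)$, drop the coprimality condition by positivity, and use \eqref{young} for each triple. With $g=g_1g_2$, the result is
\[
 \ll(XQ)^\eps\sum_{g_1,g_2,\ell}\ell'g\Big(\frac Xg+\frac{Q^2}{g^2}\Big)\sum_\chi|\alpha(g_1,g_2,\ell,\chi)|^2\ll(X+Q^2)^{1+\eps}\sum_q\|u_q\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
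It suffices to treat $X/2<D\le X$. Let $f=\sum_Nf_N$ and $\tau=x+iy$. By Parseval's identity,
\[
 \sum_{X/2<D\le X}|c_f(D)|^2\ll\int_{1/X}^{2/X}\int_0^1y^{k-\frac12}|f(\tau)|^2\,\frac{dx\,dy}{y^2}.
\]
Fix representatives $\sigma$ for $\Gamma_0(4)\backslash\SL(2,\Z)$, and for each of them a branch of the automorphy factor. Write $\gamma\in\SL(2,\Z)$ as $\gamma_0\sigma$ with $\gamma_0\in\Gamma_0(4)$, and let $(c,d)$ be its bottom row. Using the theta multiplier for $\gamma_0$, put
\[
 u_{N,\tau}(c:d)=y^{\frac k2-\frac14}\,\big((f_N|\gamma_0)|\sigma\big)(\tau).
\]
This is a well-defined function on $\Gamma_0(4N)\backslash\SL(2,\Z)=\PP^1(\Z/4N)$. Since $f_N\in S^\perp(N)$, its fibre sums vanish at every $p\mid N$. So it is new if $N$ is even. If $N$ is odd, it is an orthogonal sum of three new functions, of levels $N$, $2N$ and $4N$.

Fold the integral onto the standard fundamental domain $\mathcal F$ of $\SL(2,\Z)$. If $\tau\in\mathcal F$ and $\Im\gamma\tau\ge1/X$, then $|c\tau+d|^2\le Xy$, and so $|cd|\le2X$. By Lemma \ref{proj}, the integral is at most
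\[
 \int_{\mathcal F}\sum_{\substack{|cd|\le2X\\(c,d)=1}}\Big|\sum_{N\le Q}u_{N,\tau}(c:d)\Big|^2\frac{dx\,dy}{y^2}
 \ll(X+Q^2)^{1+\eps}\sum_{N\le Q}\int_{\mathcal F}\|u_{N,\tau}\|^2\,\frac{dx\,dy}{y^2}.
\]
The last integral equals $\|f_N\|^2$ times a constant depending only on $k$.
\end{proof}

\end{document}
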